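\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]

\newcommand{\E}{\mathbb{E}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}

\title{Stable expansions and the recompression of sums of separable
functions in arbitrarily high space dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract}
\medskip

\noindent
Iterative methods that work with sums of separable functions have to
shorten these sums again and again. Best approximations need not exist,
good ones can suffer from unbounded cancellation, and the known guarantees
for general input require a number of terms that grows exponentially with
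the dimension $d$. We show that this dependence on $d$ can be removed
entirely. A tensor whose matricizations all have rank at most $r$ is, up to
a relative error $\eps$, a sum of $\exp(C\ln^3(r/\eps))$ complex elementary
tensors, whose norms add up to at most the same multiple of its norm. On this
basis we develop a randomized iteration that reaches the best rank-$r$
approximation error of any given sum $f$ up to $\eps\|f\|$. It uses
$\exp(C\ln^6(r/\eps))$ terms, and its cost is linear in $d$ and cubic in the
length of the input. It also applies to linear equations. The reason is a
concentration effect: after random contraction of half of its variables, such
a tensor deviates from a single product in only about $\ln r$ of the others.

\section{Introduction}

The simplest way to store a function of very many variables is to write it as a
short sum
\begin{equation}\label{1.1}
u=\sum_{l=1}^r u_{l1}\otimes u_{l2}\otimes\cdots\otimes u_{ld}
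\end{equation}
of separable functions, or elementary tensors. This is the canonical format,
and the least possible $r$ is the canonical rank of $u$. Beylkin and
Mohlenkamp \cite{BM} made the format the basis of a numerical calculus, which
has been applied to the electronic Schr\"odinger equation \cite{BMP}.
Yserentant \cite{Ys} extended its reach to Laplace-like equations whose
right-hand sides depend on differences $x_i-x_j$. He represents the solution
as the trace of a function of still more variables, which is then
approximated iteratively by sums of separable functions.

Each step of such an iteration multiplies the number of terms, so the iterates
have to be recompressed. This task and the overall complexity are left open
in \cite{Ys}. The difficulty lies in the format itself. The tensors of rank at
most $r$ do not form a closed set, and the terms of a minimizing sequence can
diverge \cite{dSL}. Finding a best approximation is NP-hard even for $d=3$ and
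$r=1$ \cite{HL}. If one admits more than $r$ terms, the higher-order singular
value decomposition gives a quasi-optimal approximation with $r^{d-1}$ of them
\cite{Hackbusch}. The methods of Song, Woodruff, and Zhong \cite{SWZ} come
within a factor $1+\eps$ of the optimal error with about $(r/\eps)^{d-1}$
terms. Neither bound is of use for large $d$. Analyses of the canonical format,
such as \cite{DDGS}, therefore make the stability of the expansion a
hypothesis. Alternatively, one passes to hierarchical formats
\cite{Grasedyck,Oseledets}. These can be truncated reliably, but they depend on
a chosen dimension tree and lose a factor of order $\sqrt d$ in the error
bound.

We prove that stability need not be assumed, and that sums (\ref{1.1}) can be
recompressed with guarantees that do not depend on $d$. Every splitting of
the variables into two groups turns a tensor into a matrix. We call the largest
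rank of these matrices its cut rank. It never exceeds the canonical rank. Put
\begin{equation}\label{1.2}
L=\ln r\,\ln(1/\eps)\,\ln(r/\eps),\qquad r\ge2,\quad 0<\eps\le1/2 .
\end{equation}
Here and below, $C$ denotes absolute constants. Our first main result,
Theorem~\ref{thm3.1}, states that every tensor $u$ of cut rank at most $r$ has
an expansion into elementary tensors $z_l$ with
\begin{equation}\label{1.3}
\Big\|u-\sum_{l=1}^nz_l\Big\|\le\eps\|u\|,\qquad
\sum_{l=1}^n\|z_l\|\le\e^{CL}\|u\|,\qquad n\le\e^{CL}.
\end{equation}
For fixed $\eps$, the bound is $r^{C\ln r}$. Thus the cancellation in a sum
(\ref{1.1}) can always be bounded, at quasi-polynomial cost in $r$. Moreover,
approximability in the canonical format is governed by matrix ranks alone. An
example shows that no bound polynomial in the cut rank is possible.

The second main result, Theorem~\ref{thm4.2}, is algorithmic. Given any sum $f$
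of $R$ elementary tensors, a randomized iteration finds a stable sum $u$ of at
most $\e^{CL^2}$ elementary tensors with
\begin{equation}\label{1.4}
\|f-u\|\le\inf\big\{\|f-w\|\;\big|\;w\text{ has rank at most }r\big\}
+\eps\|f\| .
\end{equation}
It needs $\e^{CL^2}dR^3$ operations. Nothing is assumed about the terms of $f$
or $w$. The same iteration minimizes residuals of linear equations, including
the degenerate equation of \cite{Ys}.

The result closest to (\ref{1.3}) that we know is that of Eisenmann and
Uschmajew \cite{EU}. They showed that the spectral norm of a real tensor of rank
two is at least $\e^{-1/2}$ times its Euclidean norm, whatever its order. For
general $r$, the standard factor is $r^{-(d-1)/2}$. Over the complex numbers,
(\ref{1.3}) replaces it by $r^{-C\ln r}$. On the algorithmic side, Bakshi et
al.\ \cite{Bakshi} approximate the best single elementary tensor, for
two-dimensional factors, in time $d^{\,\mathrm{poly}(1/\eps)}$. Convergence
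rates for greedy rank-one methods are known under bounds on the sum of the norms
of the terms \cite{BCDD,LLM}. Such a bound is what (\ref{1.3}) supplies. Matrix
ranks are a common tool for lower bounds on the length of expansions, recently
also for Gaussian states \cite{RS,WWLL}. Here we use them in the opposite
direction.

Several ideas come from other fields. Conditioning on random variables until an
entropy budget is exhausted is used by Brand\~ao and Harrow \cite{BH} and by
Austin \cite{Austin}. Their conclusions concern averages over the variables,
whereas we need an approximation in norm. Our entropy inequality is a
quantitative relative of the no-hiding theorem \cite{BP}. That a rank $r$ is
visible on about $\ln r$ variables is, in an algebraic form, known from
polynomial identity testing \cite{ASS}. The random colorings go back to
\cite{AYZ}, and the use of sequential prediction for estimation to work such as
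\cite{YB}.

The paper has three more sections. Section~\ref{sec2} introduces random
contractions and shows that they leave little correlation between the remaining
variables. Section~\ref{sec3} converts this into the expansion (\ref{1.3}).
Section~\ref{sec4} describes the iteration and applies it to Laplace-like
equations. The entropy inequality is proved in the appendix.

\section{Tensors and their random contractions}\label{sec2}

Let $V$ be the tensor product of complex Hilbert spaces $V_1,\dots,V_d$. We call
the indices $1,\dots,d$ sites, and write $V_A$ for the product over a set $A$ of
sites. Inner products are linear in the second argument, and $xx^*$ is the
operator $y\mapsto\langle x,y\rangle x$. Besides the Hilbert space norm, we use
the spectral and the nuclear norm
\begin{equation}\label{2.1}
\|u\|_\sigma=\sup_{\|z\|=1}|\langle z,u\rangle|,\qquad
\|u\|_*=\inf\Big\{\sum_l\|z_l\|\;\Big|\;u=\sum_lz_l\Big\},
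\end{equation}
where $z$ and the $z_l$ are elementary. They satisfy
$|\langle f,u\rangle|\le\|f\|_\sigma\|u\|_*$ and
$\|u\otimes w\|_*\le\|u\|_*\|w\|_*$.

The marginal $\rho_A(u)$ is the partial trace of $uu^*$ over the sites outside
$A$. Its nonzero eigenvalues are the squared singular values of $u$, regarded as
an element of $V_A\otimes V_{A^c}$. The cut rank of $u$ is the largest rank of
the operators $\rho_A(u)$. It does not increase if linear maps are applied to
single sites, or if several sites are merged into one. A tensor of finite cut
rank lies in a product of finite-dimensional subspaces. We may therefore assume
in this and the next section that the $V_i$ are finite-dimensional.

For $x\in V_i$, let $u_x$ be the tensor on the other sites that arises from
applying $\langle x,\cdot\rangle$ at site $i$. Let $\nu$ be a measure on $V_i$
with $\int xx^*\dd\nu=I$. A random contraction of a unit tensor $u$ at site $i$
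draws $x$ from the probability measure $\|u_x\|^2\dd\nu(x)$ and replaces $u$ by
$u'=u_x/\|u_x\|$. This does not increase the cut rank, and
\begin{equation}\label{2.2}
\E\,\rho_A(u')=\rho_A(u),\qquad i\notin A.
\end{equation}
Two measures $\nu$ will occur: the counting measure on an orthonormal basis, and
the standard complex Gaussian measure. In the second case we speak of a Gaussian
contraction. The joint law of Gaussian contractions at several sites does not
depend on their order.

For a unit tensor, we measure the correlation of site $i$ with the other sites
by its impurity
\begin{equation}\label{2.3}
\iota_i(u)=1-\tr\rho_i(u)^2 .
\end{equation}
This is a concave function of the marginal. Let $S(\rho)=-\tr\rho\ln\rho$ be the
von Neumann entropy. The following lemma says that a Gaussian contraction
reduces the entropy in proportion to the impurity, with a constant that does not
depend on any of the dimensions.

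\begin{lemma}\label{lm2.1}
Let $u$ be a unit vector in $V_i\otimes H_1\otimes H_2$, and let $S_1$ and $S_2$
be the entropies of its marginals on $H_1$ and $H_2$. Let $S'$ be the common
entropy of the two marginals of its Gaussian contraction $u'\in H_1\otimes H_2$.
Then
\begin{equation}\label{2.4}
S_1+S_2-2\,\E S'\ge\tfrac29\,\iota_i(u).
\end{equation}
\end{lemma}

The proof is given in the appendix. Since no marginal has entropy above $\ln r$,
the lemma limits the total impurity that can survive random contractions.

\begin{theorem}\label{thm2.1}
Let $u$ be a unit tensor of cut rank at most $r$. Select each site independently
with probability $q>0$, and let $u'$ arise from Gaussian contractions at the
selected sites. Then
\begin{equation}\label{2.5}
\E\sum_{i\ \mathrm{not\ selected}}\iota_i(u')\le\frac{9\ln r}{q}.
\end{equation}
\end{theorem}

\begin{proof}
Let $\Phi(u)$ be the mean of $S(\rho_A(u))$ over all sets $A$ of sites, so that
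$0\le\Phi(u)\le\ln r$. Fix a site $i$, and pair each set $A$ that does not
contain $i$ with $A\cup\{i\}$. Complementary marginals have the same entropy. The
two entropies in such a pair are therefore the numbers $S_1$ and $S_2$ of
Lemma~\ref{lm2.1}, with $H_1=V_A$ and $H_2$ the product over the remaining sites.
Thus a Gaussian contraction at $i$ lowers $\Phi$ in the mean by at least
$\iota_i/9$.

Assign independent times, uniformly distributed on $[0,1]$, to the sites, and
contract all sites in this order. The expected impurities of the sites,
each taken just before its contraction, then add up to at most $9\ln r$. Let
$h_i(t)$ be the expected impurity of site $i$ after every other site has been
contracted independently with probability $t$. We have shown that
\[
\sum_i\int_0^1h_i(t)\dd t\le9\ln r .
\]
By (\ref{2.2}) and concavity, the $h_i$ are nonincreasing. Hence
$q\sum_ih_i(q)\le9\ln r$. The left-hand side of (\ref{2.5}) equals
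$(1-q)\sum_ih_i(q)$.
\end{proof}

\section{The concentration around elementary tensors}\label{sec3}

A center is a family $v$ of unit vectors $v_i\in V_i$. To a center we assign the
mutually orthogonal projections
\begin{equation}\label{3.1}
E_J=\bigotimes_{i\in J}(I-v_iv_i^*)\otimes\bigotimes_{i\notin J}v_iv_i^*,
\qquad
\Pi_j=\sum_{|J|=j}E_J,\qquad \Pi_{\le k}=\sum_{j\le k}\Pi_j .
\end{equation}
For a unit tensor $u$, the numbers $\|E_Ju\|^2$ form the distribution of a random
set $J$, which we call the set of excited sites. In the natural center of $u$,
each $v_i$ is an eigenvector of $\rho_i(u)$ for the largest eigenvalue. As this
eigenvalue is at least $\tr\rho_i(u)^2$, in this case
\begin{equation}\label{3.2}
\E|J|\le\sum_i\iota_i(u).
\end{equation}
Theorem~\ref{thm2.1} thus produces tensors with few excited sites. Their
positions are still spread over all $d$ sites, but two identities allow us to
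treat them collectively.

Let $j\ge1$, and give the sites independent, uniformly distributed colors
$c\in\{1,\dots,j\}$. Let $P_c$ be the projection $\Pi_1$ on the sites of color
$c$, and $P_c=0$ if there are none. Then $P=P_1\otimes\cdots\otimes P_j$ is the
sum of the $E_J$ for which $J$ contains exactly one site of each color.
Consequently
\begin{equation}\label{3.3}
\E P=\pi_j\Pi_j,\qquad \pi_j=j!/j^j\ge\e^{-j}.
\end{equation}
A unit vector $y$ in the range of $P_c$ is a sum over the sites $i$ of color $c$.
Its $i$-th term has a factor $\eta_i\perp v_i$ at site $i$ and the factors of the
center at the other sites, and $\sum\|\eta_i\|^2=1$. Therefore
\begin{equation}\label{3.4}
y=\frac1{2\pi}\int_0^{2\pi}\e^{-\mathrm{i}\theta}z(\theta)\dd\theta,\qquad
z(\theta)=\bigotimes_i\big(v_i+\e^{\mathrm{i}\theta}\eta_i\big),\qquad
\|z(\theta)\|^2=\prod_i(1+\|\eta_i\|^2)\le\e .
\end{equation}

\begin{lemma}\label{lm3.1}
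For every center and every unit tensor $w$ of cut rank at most $r$,
\begin{equation}\label{3.5}
\|\Pi_{\le k}w\|_*\le2\,(\e^2r)^{k/2}.
\end{equation}
\end{lemma}

\begin{proof}
Let $j\ge1$. After merging the sites of equal color, $Pw$ is a tensor of order $j$
and cut rank at most $r$. Expand it in orthonormal bases of the ranges of its $j$
one-site marginals. This gives at most $r^j$ mutually orthogonal multiples of
products $y_1\otimes\cdots\otimes y_j$, with unit vectors $y_c$ in the range of
$P_c$. By (\ref{3.4}), $\|y_c\|_*\le\sqrt\e$. The Cauchy--Schwarz inequality
yields $\|Pw\|_*\le(\e r)^{j/2}\|Pw\|$. By (\ref{3.3}),
$\E\|Pw\|^2\le\pi_j$, and so
\[
\|\Pi_jw\|_*\le\pi_j^{-1}\,\E\|Pw\|_*\le\pi_j^{-1/2}(\e r)^{j/2}\le(\e^2r)^{j/2}.
\]
The resulting bound is trivial for $j=0$. Summation over $j\le k$ proves the
lemma.
\end{proof}

Theorem~\ref{thm2.1} controls only the mean number of excited sites. To obtain
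exponentially small errors, we test a proposed center on fresh sites, and start
again if it fails the test.

\begin{lemma}\label{lm3.2}
Let $u$ be a unit tensor of cut rank at most $r\ge2$, let $m\ge1$ be an integer,
and let $k=\lceil8m(m+36\ln r)\rceil$. To every set $A$ of sites one can assign
random tensors $w,\widetilde w\in V_A$ with
\begin{equation}\label{3.6}
\E\,ww^*=\rho_A(u),\qquad\|\widetilde w\|_*\le2\,(\e^2r)^{k/2},
\end{equation}
such that the mean of $\E\|w-\widetilde w\|^2$ over all sets $A$ is at most
$3\cdot2^{-m}$.
\end{lemma}

\begin{proof}
Put each site independently into $A$ with probability $1/2$, and into each of
$2m$ further sets $B_1,B_1',\dots,B_m,B_m'$ with probability $1/(4m)$. We proceed
in at most $m$ stages.

In stage $l$, we first apply Gaussian contractions at the sites of $B_l$. Let $v$
be the natural center of the resulting tensor. We then contract each site
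$i\in B_l'$ at random in an orthonormal basis that contains $v_i$, and count the
number $Z$ of outcomes different from $v_i$. If $Z\le Z_0=36\ln r$, we accept $v$
and stop. Otherwise we pass to the next stage.

At the end, we apply Gaussian contractions at all remaining sites outside $A$ and
call the result $w$. We set $\widetilde w=\Pi_{\le k}w$, formed with the accepted
center restricted to $A$, and $\widetilde w=0$ if no center was accepted. For
fixed sets $A,B_l,B_l'$, only sites outside $A$ are contracted. So (\ref{3.6})
follows from (\ref{2.2}) and Lemma~\ref{lm3.1}.

It remains to estimate the error. Condition on everything that precedes stage
$l$, including the sets already used. The assignments of the remaining sites are
then still independent, and each of them belongs to $B_l$ with the same
probability $q\ge1/(4m)$. Once $B_l$ has been contracted, each remaining site
belongs to $B_l'$ with the same probability $q'$, where
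$1/(4m)\le q'\le1/(2m)$. Let $J$ be the set of excited sites at this moment. It
is independent of the assignments of the remaining sites, and $Z$ is distributed
as $|J\cap B_l'|$. By Theorem~\ref{thm2.1} and (\ref{3.2}),
\[
\E Z\le\frac1{2m}\cdot36\,m\ln r=\frac{Z_0}2 .
\]
The stage therefore fails with probability at most $1/2$.

The projections $E_J$ commute, and later contractions preserve the marginal on $A$
in the mean. Acceptance in this stage thus contributes to
$\E\|w-\widetilde w\|^2$ the probability that $|J\cap B_l'|\le Z_0$ and
$|J\cap A|>k$. Given $J$, the number $|J\cap B_l'|$ is binomially distributed.
The contribution is therefore at most
\[
2^{Z_0}\,\E\big[2^{-|J\cap B_l'|}\,1_{|J|>k}\big]
\le2^{Z_0}(1-q'/2)^k\le\e^{Z_0-k/(8m)}\le2^{-m}.
\]
Stage $l$ is reached with probability at most $2^{1-l}$, and all stages fail with
probability at most $2^{-m}$. This gives the bound $3\cdot2^{-m}$.
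\end{proof}

The lemma describes one half of the sites. A regularized projection joins the two
halves.

\begin{theorem}\label{thm3.1}
Let $u$ have cut rank at most $r\ge2$, let $0<\eps\le1/2$, and let $L$ be given by
{\rm(\ref{1.2})}. Then there are $n\le\e^{CL}$ elementary tensors $z_l$ with
\begin{equation}\label{3.7}
\Big\|u-\sum_{l=1}^nz_l\Big\|\le\eps\|u\|,\qquad
\sum_{l=1}^n\|z_l\|\le\e^{CL}\|u\| .
\end{equation}
The constant $C$ depends neither on $d$ nor on the spaces $V_i$.
\end{theorem}

\begin{proof}
Let $\|u\|=1$ and $\delta=\eps/12$. Let $m$ be the least integer with
$6\cdot2^{-m}\le\delta^2$, and put $G=2(\e^2r)^{k/2}$ with $k$ from
Lemma~\ref{lm3.2}. Then $\ln G\le CL$. A uniformly chosen set and its complement
have the same law. Hence there is a set $A$ such that
$\E\|w-\widetilde w\|^2\le\delta^2$ holds both for $A$ and for $A^c$.

For the set $A$, define
\[
\tau=\E\,\widetilde w\widetilde w^*,\qquad\lambda=\delta^2/r,\qquad
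\Lambda=\tau(\tau+\lambda)^{-1}.
\]
Then $0\le\Lambda\le I$. Since
$\Lambda y=\E[\langle\widetilde w,(\tau+\lambda)^{-1}y\rangle\widetilde w]$, the
Cauchy--Schwarz inequality gives
\begin{equation}\label{3.8}
\|\Lambda y\|_*\le G\,\langle y,\tau(\tau+\lambda)^{-2}y\rangle^{1/2}
\le\frac{G}{2\sqrt\lambda}\,\|y\|,\qquad y\in V_A .
\end{equation}

Let $Q$ be the projection onto the range of $\rho_A(u)$. It has rank at most $r$,
and $Qw=w$ almost surely. The eigenvalues $\tau_1\ge\tau_2\ge\cdots$ of $\tau$
therefore satisfy
\[
\sum_{j>r}\tau_j\le\tr\tau(I-Q)=\E\|(I-Q)(\widetilde w-w)\|^2\le\delta^2 .
\]
It follows that
\[
\E\|(I-\Lambda)\widetilde w\|^2=\sum_j\frac{\tau_j\lambda^2}{(\tau_j+\lambda)^2}
\le r\lambda+\delta^2=2\delta^2 .
\]
By (\ref{3.6}) and the triangle inequality,
\[
\|u-(\Lambda\otimes I)u\|=\big(\E\|(I-\Lambda)w\|^2\big)^{1/2}\le3\delta .
\]

Let $\Lambda'$ be the corresponding operator for $A^c$, and put
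$\widetilde u=(\Lambda\otimes\Lambda')u$. Then $\|u-\widetilde u\|\le6\delta=\eps/2$.
The singular values of $u$ across the cut $A$ add up to at most $\sqrt r$. Applying
(\ref{3.8}) to the singular vectors gives
\[
\|\widetilde u\|_*\le K:=\frac{r^{3/2}G^2}{4\delta^2}\le\e^{CL}.
\]

The last step is Maurey's sampling argument \cite{Pisier}. The tensor
$\widetilde u$ is the expected value of a random elementary tensor of norm at most
$K$. The average of $n$ independent copies has mean square error at most $K^2/n$.
For $n=\lceil4K^2/\eps^2\rceil$, some realization satisfies (\ref{3.7}).
\end{proof}

The error $\eps$ cannot be dispensed with. The tensor $y$ in (\ref{3.4}) has cut
rank at most two, but in general its canonical rank equals the number of its
sites. For the best approximation by a single term, no such parameter is needed.

\begin{theorem}\label{thm3.2}
Every tensor $u$ of cut rank at most $r\ge2$ satisfies
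\begin{equation}\label{3.9}
\|u\|_\sigma\ge r^{-C\ln r}\|u\| .
\end{equation}
\end{theorem}

\begin{proof}
Take $\eps=1/2$ in (\ref{3.7}). Then
$\frac12\|u\|^2\le|\langle u,\sum z_l\rangle|\le\e^{CL}\|u\|_\sigma\|u\|$.
\end{proof}

Two examples show the limits of these theorems. The determinant, as a tensor in
$(\mathbb{C}^d)^{\otimes d}$, has cut rank at most $r=2^d$ and norm $\sqrt{d!}$.
By Hadamard's inequality, its spectral norm is one. The exponent $C\ln r$ in
(\ref{3.9}) can therefore not be replaced by anything of smaller order than
$\ln\ln r$. Secondly, complex terms are indispensable. The real part of
$(1,\mathrm{i})^{\otimes d}$ has cut rank two and norm $2^{(d-1)/2}$. Its inner
product with the real product of the vectors $(\cos\theta_i,\sin\theta_i)$ is
$\cos(\theta_1+\dots+\theta_d)$, and thus at most one.

Theorem~\ref{thm3.1} also transfers bounds on singular values, such as those of
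\cite{KU}, to the canonical format. Let $Bu=f$ with $\|I-B\|\le q<1$. Suppose that
$f$ has cut rank at most $r$, and that the operator $B$, regarded as a tensor, has
cut rank at most $s$. The sum of the first $k$ terms of the Neumann series has cut
rank at most $r(s+1)^k$ and relative error at most $q^k$. Hence $u$ can be
approximated with relative error $\eps$ by $\exp(C_{q,s}\ln^3(r/\eps))$ elementary
tensors, for all $d$. A sum of one-site operators has cut rank at most two, and
its square, which couples all pairs of sites, has cut rank at most three.

\section{The iterative procedure}\label{sec4}

We now turn to the computation of such expansions, assuming exact arithmetic. An
operation is an arithmetic operation, the generation of a random number, or an
inner product or linear combination of two vectors in one of the spaces $V_i$. The
diagonalization of a Hermitian matrix of order $R$ counts as $O(R^3)$ operations.
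If $f$ is a sum of $R$ elementary tensors, its factors at each site span a space of
dimension at most $R$. The $V_i$ themselves may be infinite-dimensional.

By Theorem~\ref{thm3.1}, a tensor that correlates with one of low rank also
correlates with an elementary tensor. The task is to find such an elementary
tensor. We first determine it up to a few sites. Let $f$ be a unit tensor, and
apply Gaussian contractions at the sites $1,\dots,d$ in turn. Let $\rho_i$ be the
marginal at site $i$ just before this site is contracted. Let $v_i$ be a unit
eigenvector of $\rho_i$ for the largest eigenvalue.

\begin{lemma}\label{lm4.1}
Let $a=a_1\otimes\cdots\otimes a_d$, with unit vectors $a_i$, satisfy
$|\langle a,f\rangle|^2\ge\omega$, where $0<\omega\le1/2$. Put $\ell=\ln(1/\omega)$.
Then, with probability at least $\omega^2/4$,
\begin{equation}\label{4.1}
\sum_{i=1}^d\big(1-|\langle a_i,v_i\rangle|^2\big)\le72\,\ell .
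\end{equation}
\end{lemma}

\begin{proof}
We may assume that the $V_i$ are finite-dimensional. Write
$f(x)=\langle x_1\otimes\cdots\otimes x_d,f\rangle$, and define $a(x)$ likewise.
With respect to the Gaussian measure, the outcomes $x$ of the contractions have the
density $|f(x)|^2$. Let $\mathcal P$ be their law, and let $\mathcal Q$ be the
product measure with density $|a(x)|^2$.

Decompose $x_i=\xi_ia_i+x_i^\perp$ with $x_i^\perp\perp a_i$. The measure
$\mathcal Q$ is invariant under multiplication of all $x_i^\perp$ by a common number
$\zeta$ of modulus one. The quotient $f(x)/a(x)$ is a polynomial in $\bar\zeta$
whose value at zero is $\langle a,f\rangle$. The logarithm of its modulus is
subharmonic. Hence the relative entropy satisfies
\begin{equation}\label{4.2}
D(\mathcal Q\|\mathcal P)=-\E_{\mathcal Q}\ln|f(x)/a(x)|^2
\le-\ln|\langle a,f\rangle|^2\le\ell .
\end{equation}

Given the earlier outcomes, $x_i$ has the density $\langle x_i,\rho_ix_i\rangle$
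under $\mathcal P$, and the density $|\langle a_i,x_i\rangle|^2$ under
$\mathcal Q$. Their difference is $Y=\langle x_i,Xx_i\rangle$, where
$X=\rho_i-a_ia_i^*$ has trace zero. Under the Gaussian measure, $Y$ is a linear
combination of independent centered exponential variables. So
$\E Y^2=\|X\|_2^2$ and $\E Y^4\le9\|X\|_2^4$, with $\|\cdot\|_2$ the
Hilbert--Schmidt norm. H\"older's inequality gives $\E|Y|\ge\|X\|_2/3$. By
Pinsker's inequality, the conditional relative entropy is at least $\|X\|_2^2/18$.

As $v_iv_i^*$ is a rank-one projection closest to $\rho_i$,
\[
1-|\langle a_i,v_i\rangle|^2=\tfrac12\|a_ia_i^*-v_iv_i^*\|_2^2\le2\|X\|_2^2 .
\]
By the chain rule and (\ref{4.2}), the sum in (\ref{4.1}) thus has mean at most
$36\,\ell$ under $\mathcal Q$. The event $\mathcal E$ that (\ref{4.1}) holds
therefore has $\mathcal Q(\mathcal E)\ge1/2$. Finally,
\[
\ell\ge D(\mathcal Q\|\mathcal P)\ge
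\mathcal Q(\mathcal E)\ln\frac1{\mathcal P(\mathcal E)}-\ln2 ,
\]
which gives $\mathcal P(\mathcal E)\ge\omega^2/4$.
\end{proof}

The remaining deviation is found with the colorings of Section~\ref{sec3}. Put
\begin{equation}\label{4.3}
k=\lceil110\,\ell\rceil,\qquad b=\frac{\e^{-k}\sqrt\omega}{4(k+1)},\qquad
N=\lceil4k^2/b^2\rceil .
\end{equation}
One trial consists of the following steps.
\begin{enumerate}
\item Compute the center $v$ as above.
\item Draw $j$ uniformly from $\{0,\dots,k\}$. If $j\ge1$, draw a coloring with $j$
colors and form $g=Pf$, regarded as a tensor of order $j$. If $j=0$ or $g=0$,
return $v_1\otimes\cdots\otimes v_d$.
\item For each color $c$, compute orthonormal eigenvectors of $\rho_c(g)$ for the $N$
largest positive eigenvalues, or for all of them if there are fewer. Draw one of
these, $y_c$, uniformly.
\item Draw independent uniform angles $\theta_c$. Form the tensors $z_c(\theta_c)$
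assigned to the $y_c$ by (\ref{3.4}), and return their normalized tensor product.
\end{enumerate}

\begin{theorem}\label{thm4.1}
Let $f$ be a sum of $R$ elementary tensors with $\|f\|=1$ and
$\|f\|_\sigma^2\ge\omega$, where $0<\omega\le1/2$. Put $\ell=\ln(1/\omega)$. One
trial takes $O(dR^3)$ operations. With probability at least $\e^{-C\ell^2}$, it
returns an elementary unit tensor $z$ with
\begin{equation}\label{4.4}
|\langle z,f\rangle|\ge\e^{-C\ell^2}.
\end{equation}
\end{theorem}

\begin{proof}
Let $a$ attain the spectral norm, and assume that (\ref{4.1}) holds. For the tensor
$a$, the sites are excited independently, with the probabilities
$p_i=1-|\langle a_i,v_i\rangle|^2$. Hence
\[
\|a-\Pi_{\le k}a\|^2\le2^{-k}\prod_i(1+p_i)\le2^{-k}\e^{72\ell}\le\omega/4 .
\]
So there is a $j\le k$ with $|\langle\Pi_ja,f\rangle|\ge\sqrt\omega/(2k+2)$. It is
drawn with probability $1/(k+1)$. If $j=0$, we are done.

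Let $j\ge1$. By (\ref{3.3}), the random variable $|\langle Pa,f\rangle|$ has mean at
least $2b$. As it is bounded by one, it is at least $b$ with probability at least
$b$. Assume that this is the case. As a tensor of order $j$, $Pa$ is elementary and
has norm at most one, and $|\langle Pa,g\rangle|\ge b$.

Let $Q_c$ be the projection onto the span of the eigenvectors computed in step~3.
Since $\|g\|\le1$, the other eigenvalues of $\rho_c(g)$ are at most $1/N$. Thus
$|\langle y,(I-Q_c)g\rangle|\le N^{-1/2}$ for all elementary tensors $y$ of order $j$
and norm at most one. Inserting the $Q_c$ one after the other gives
\[
\|(Q_1\otimes\cdots\otimes Q_j)g\|\ge b-kN^{-1/2}\ge b/2 .
\]
One of the at most $N^k$ possible products $y=y_1\otimes\cdots\otimes y_j$ in step~3
therefore satisfies
\[
|\langle y,f\rangle|=|\langle y,g\rangle|\ge b':=\tfrac12\,bN^{-k/2}.
\]
It is drawn with probability at least $N^{-k}$.

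By (\ref{3.4}), the product $z'$ of the $z_c(\theta_c)$ has norm at most $\e^{k/2}$,
and $\E|\langle z',f\rangle|\ge b'$. So $|\langle z',f\rangle|\ge b'/2$ with
probability at least $\e^{-k/2}b'/2$. As $k$, $\ln(1/b)$, and $\ln N$ are at most
$C\ell$, all the bounds obtained are at least $\e^{-C\ell^2}$.

It remains to count operations. Orthonormalizing the factors at all sites takes
$O(dR^3)$ operations. The marginals $\rho_i$ are obtained from entrywise products of
the Gram matrices of the sites still to come, at a cost of $O(R^3)$ each. To draw
$x_i$, one picks an eigenvector of $\rho_i$ with probability equal to its eigenvalue.
The corresponding coordinate is drawn from the density $|\xi|^2$ with respect to the
Gaussian measure, and the others are standard Gaussian. Finally, $g$ is a sum of $R$
elementary tensors of order $j$, and $j\le d$ unless $g=0$. The Gram matrices of its
factors, and from these the $y_c$, are computed in $O(dR^3)$ operations.
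\end{proof}

We treat recompression and the solution of equations together. Let $B$ be a linear
operator on $V$ with $\|B\|\le1$. Assume that $B$ and $B^*$ map every elementary
tensor to a sum of at most $s$ elementary tensors, which can be computed in $O(sd)$
operations. Starting from $u_0=0$, we iterate as follows:
\begin{equation}\label{4.5}
g_n=B^*(f-Bu_n),\qquad c_n=\langle z_n,g_n\rangle,\qquad
u_{n+1}=t_n(u_n+c_nz_n).
\end{equation}
Here $z_n$ is the elementary unit tensor with the largest $|c_n|$ among the results of
repeated trials for $g_n/\|g_n\|$. The factor $t_n\in[0,1]$ minimizes
$\|f-Bu_{n+1}\|$. We stop if $g_n=0$. This is a weak greedy iteration with rescaling,
of the kind studied in \cite{BCDD,Petrova}. Each step adds only one term.

\begin{theorem}\label{thm4.2}
Let $f$ be a sum of $R$ elementary tensors. Let $r\ge2$ and $0<\eps,\delta\le1/2$, and
let $L$ be given by {\rm(\ref{1.2})}. The parameters of the iteration {\rm(\ref{4.5})}
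can be chosen such that it returns a sum $u$ of at most $M\le\e^{CL^2}$ elementary
tensors, whose norms add up to at most $\sqrt M\,\|f\|$, in
\begin{equation}\label{4.6}
\e^{CL^2}\,d\,s^6R^3\ln(1/\delta)
\end{equation}
operations. With probability at least $1-\delta$,
\begin{equation}\label{4.7}
\|f-Bu\|\le\|f-Bw\|+\eps\max(\|f\|,\|w\|)
\end{equation}
holds for all tensors $w$ of cut rank at most $r$.
\end{theorem}

\begin{proof}
Let $K\le\e^{CL}$ be the bound of Theorem~\ref{thm3.1} for the accuracy $\eps/2$. We
run the trials with $\omega=(\eps/2K)^2$, so that $\ln(1/\omega)\le CL$. Let
$\kappa\ge\e^{-CL^2}$ be the bound of Theorem~\ref{thm4.1}, both for the probability
and for the inner product. We perform
$M=\lceil2\ln(1/\eps)/(\kappa\eps)^2\rceil$ steps, with
$\lceil\ln(M/\delta)/\kappa\rceil$ trials each. With probability at least $1-\delta$,
the implication
\begin{equation}\label{4.8}
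\|g_n\|_\sigma^2\ge\omega\|g_n\|^2\quad\Longrightarrow\quad|c_n|\ge\kappa\|g_n\|
\end{equation}
then holds in all steps. Each $g_n$ has at most $s(R+sM)$ terms, which gives
(\ref{4.6}).

Let $e_n=f-Bu_n$. Since $\|Bz_n\|\le1$, and by the choice of $t_n$,
\begin{equation}\label{4.9}
\|e_{n+1}\|^2\le\|e_n\|^2-|c_n|^2,\qquad
\operatorname{Re}\langle e_n,Bu_n\rangle\ge0 .
\end{equation}
The first inequality shows that $\sum|c_n|\le\sqrt M\,\|f\|$. As $t_n\le1$, this
bounds the sum of the norms of the terms.

Suppose that (\ref{4.8}) holds, but that (\ref{4.7}) fails for some $w$. Then
$w\ne0$, because the residuals do not increase. For the same reason,
$\|e_n\|>\|f-Bw\|+\eps\|w\|$ in every step. By (\ref{4.9}),
\[
\operatorname{Re}\langle g_n,w\rangle
=\|e_n\|^2+\operatorname{Re}\langle e_n,Bu_n\rangle
-\operatorname{Re}\langle e_n,f-Bw\rangle\ge\eps\|e_n\|\|w\| .
\]
In particular, $\eps\|e_n\|\le\|g_n\|\le\|e_n\|$. Now replace $w$ by its expansion from
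Theorem~\ref{thm3.1}. This changes the inner product by at most
$\frac\eps2\|e_n\|\|w\|$. It follows that $\|g_n\|_\sigma\ge\eps\|g_n\|/(2K)$. Hence
$|c_n|\ge\kappa\eps\|e_n\|$ by (\ref{4.8}), and
\[
\|e_M\|^2\le(1-\kappa^2\eps^2)^M\|f\|^2\le\eps^2\|f\|^2 .
\]
So (\ref{4.7}) holds after all, a contradiction.
\end{proof}

For $B=I$, we may replace $w$ by its multiple closest to $f$, which has norm at most
$\|f\|$. This proves (\ref{1.4}). The best approximation error enters with the factor
one, and the number of terms depends neither on $d$ nor on $R$.

Theorem~\ref{thm4.2} does not require $B$ to be invertible. It therefore applies to the
equation of \cite{Ys}. There the solution of $-\Delta u+\mu u=F(Tx)$, $\mu>0$, is the
trace $U(Tx)$ of a function on a space $\mathbb{R}^d$ of higher dimension, given by
\begin{equation}\label{4.10}
(\|T^t\xi\|^2+\mu)\,\widehat U(\xi)=\widehat F(\xi).
\end{equation}
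Let $p(\xi)=\prod p_i(\xi_i)$ be a product of probability densities, and let
$V=L_2(\mathbb{R}^d,\mathrm{d}\xi/p)$. This is a tensor product of Hilbert spaces. By
the Cauchy--Schwarz inequality, its norm dominates the $L_1$-norm, with constant one.
If $F$ is separable, the choice $p=|\widehat F|/\|\widehat F\|_{L_1}$ makes the two
norms of $\widehat F$ equal.

Let $\alpha(\xi)$ be a sum of $s_0$ Gauss functions with
$0\le\alpha(\xi)\le2/(\|\xi\|^2+\mu)$, such as the approximate inverses used in
\cite{Ys}. With $\beta=2\max(1,\|T\|^2)$, let $B$ be the multiplication by
$\alpha(\xi)(\|T^t\xi\|^2+\mu)/\beta$. Then $\|B\|\le1$ and $s\le s_0(d^2+1)$, if
one-dimensional multiplications count as operations. Apply the iteration to
$f=\widehat F$, and call its result $W$. Then $\widehat U_*=\alpha W/\beta$ is a sum of
at most $s_0M$ separable functions, and
\begin{equation}\label{4.11}
\int(\|T^t\xi\|^2+\mu)\,|\widehat U(\xi)-\widehat U_*(\xi)|\dd\xi\le\|f-BW\| .
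\end{equation}
The left-hand side bounds the error of the trace and of its derivatives up to order two
\cite[Lemma~2.1]{Ys}. By (\ref{4.7}), the right-hand side is, up to the tolerance, no
larger than for any competitor of rank $r$. For given $r$ and $\eps$, the total cost is
polynomial in $d$, $s_0$, and the number of terms of $F$.

These are complexity bounds. Their constants are far too large to recommend the trials
for practical use in their present form, and we have not analyzed rounding errors.
Three questions remain open. The first is the true exponent in (\ref{3.9}), which lies
between the orders $\ln\ln r$ and $\ln r$. The second is whether the nuclear norm of
$u$ itself, and not only that of an approximation, is at most $r^{C\ln r}\|u\|$. The
third concerns the symmetry-preserving recompression asked for in \cite{Ys}. For a
finite group of unitary maps that preserve elementary tensors, one can take for $B$ the
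projection onto the symmetric or antisymmetric tensors, with $s$ the order of the
group. For the permutations of many electrons, this is not efficient.

\section*{Appendix. Proof of the entropy inequality}

We first prove a version of Lemma~\ref{lm2.1} for $V_i=\mathbb{C}^2$. In this version,
the contraction is done in the eigenbasis of one of the three Pauli matrices $\sigma$,
chosen uniformly at random. Write $\rho=\rho_i(u)$ and
\[
u=\sum_{a,b}m_{ab}\otimes e_a\otimes f_b,\qquad p_{ab}=\|m_{ab}\|^2 .
\]
Here the $e_a$ and $f_b$ are orthonormal eigenvectors of the marginals on $H_1$ and
$H_2$, for the positive eigenvalues $r_a=\sum_bp_{ab}$ and $c_b=\sum_ap_{ab}$. For a
Hermitian matrix $X$ of order two, put
\[
N_{bb'}=\sum_am_{ab}m_{ab'}^*,\qquad
J_2(X)=\sum_{b,b'}\frac{2\,|\tr XN_{bb'}|^2}{c_b+c_{b'}} .
\]
Define $J_1(X)$ likewise, with the roles of $H_1$ and $H_2$ exchanged. Note that
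$J_1(I)=J_2(I)=1$.

Let $X$ run through $I$ and the Pauli matrices. Then
$\sum_X|\tr XN|^2=2\|N\|_2^2$ for every matrix $N$. With
$g^b_{aa'}=\langle m_{a'b},m_{ab}\rangle$, we have
$\|N_{bb'}\|_2^2=\sum_{a,a'}g^b_{aa'}\overline{g^{b'}_{aa'}}$. We keep only the terms
with $a=a'$ and use $x^2\ge2xy-y^2$ with $y=r_a\e^{-tr_a}$. This gives
\begin{align*}
\sum_XJ_2(X)&=4\int_0^\infty\sum_{a,a'}\Big|\sum_b\e^{-tc_b}g^b_{aa'}\Big|^2\dd t\\
&\ge4\int_0^\infty\sum_a\Big(2r_a\e^{-tr_a}\sum_b\e^{-tc_b}p_{ab}
-r_a^2\e^{-2tr_a}\Big)\dd t
=8\sum_{a,b}\frac{p_{ab}\,r_a}{r_a+c_b}-2 .
\end{align*}
The same holds for $J_1$, with $c_b$ in the numerator. Adding the two inequalities and
removing the terms $X=I$ gives $\sum_\sigma(J_1(\sigma)+J_2(\sigma))\ge2$. Since
$\sum_\sigma(\tr\sigma\rho)^2=2\tr\rho^2-1$, it follows that
\begin{equation}\tag{A.1}
\sum_\sigma\sum_{j=1}^2\big(J_j(\sigma)-(\tr\sigma\rho)^2\big)\ge4\,(1-\tr\rho^2).
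\end{equation}

Fix $\sigma$, and let $\xi=\pm1$ be the eigenvalue selected by the contraction. Let $H$
be the Hermitian operator on $H_2$ with the entries
$2\tr(\sigma N_{bb'})/(c_b+c_{b'})$. This is the symmetric logarithmic derivative of
quantum estimation theory. Contract $H_2$ at random in an eigenbasis of $H$, and let
$Y$ be the selected eigenvalue. Directly from the definitions,
\[
\E Y=\E\xi=\tr\sigma\rho,\qquad\E Y^2=\E\,\xi Y=J_2(\sigma).
\]
The variance of $Y$ thus equals its covariance with $\xi$. By the Cauchy--Schwarz
inequality, the variance of $\E[\xi|Y]$ is at least $J_2(\sigma)-(\tr\sigma\rho)^2$.

Holevo's bound \cite[Theorem~12.1]{NC} states that the mutual information between the
label $\xi$ of a random state $\rho_\xi$ and the outcome of any measurement on it is at
most $S(\E\rho_\xi)-\E S(\rho_\xi)$. Together with Pinsker's inequality, it gives
\[
S_2-\E S'\ge I(\xi;Y)\ge\tfrac12\operatorname{Var}\E[\xi|Y]
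\ge\tfrac12\big(J_2(\sigma)-(\tr\sigma\rho)^2\big).
\]
The same holds for $H_1$. Averaging over $\sigma$ and using (A.1), we obtain
\begin{equation}\tag{A.2}
S_1+S_2-2\,\E S'\ge\tfrac23\,(1-\tr\rho^2).
\end{equation}

Now let $V_i$ have arbitrary dimension. Let $G:V_i\to\mathbb{C}^2$ be a matrix with
independent standard complex Gaussian entries. Draw $G$ from the Gaussian measure
weighted by $\|Gu\|^2/2$, replace $u$ by $Gu/\|Gu\|$, and then perform the contraction
just analyzed. For each unit vector $y$, the vector $G^*y$ is standard Gaussian. The two
steps together therefore form a Gaussian contraction of $u$. The first step preserves
the marginals on $H_1$ and $H_2$ in the mean. By concavity, it does not increase their
expected entropies.

Put $W=G\rho G^*$. After the first step, the impurity is $2\det W/(\tr W)^2$. Its mean
is $\E[\det W/\tr W]$, where $\E$ now refers to the unweighted Gaussian measure. Let
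$\lambda_s$ be the eigenvalues of $\rho$, and let $g_s$ be the columns of $G$ in an
eigenbasis. Then
\[
\det W=\sum_{s<t}\lambda_s\lambda_t\,|\det(g_s,g_t)|^2,\qquad
\tr W=\sum_j\lambda_j\|g_j\|^2 .
\]
One has $\E|\det(g_s,g_t)|^2=2$. The mean of $|\det(g_s,g_t)|^2\|g_j\|^2$ is $6$ for
$j\in\{s,t\}$ and $4$ otherwise. Hence $\E\det W=1-\tr\rho^2$ and
$\E[\det W\tr W]\le3\,\E\det W$. If $\E\det W>0$, the Cauchy--Schwarz inequality gives
\[
\E\,\frac{\det W}{\tr W}\ge\frac{(\E\det W)^2}{\E[\det W\tr W]}
\ge\tfrac13\,(1-\tr\rho^2),
\]
and otherwise this bound is trivial. Combined with (A.2), it proves (\ref{2.4}).
\hfill$\square$

\begin{thebibliography}{99}\small

\bibitem{ASS}
Agrawal, M., Saha, C., Saxena, N.: Quasi-polynomial hitting-set for set-depth-$\Delta$
formulas. Proc. STOC 2013, 321--330

\bibitem{AYZ}
Alon, N., Yuster, R., Zwick, U.: Color-coding. J. ACM {\bf 42}, 844--856 (1995)

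\bibitem{Austin}
Austin, T.: Multi-variate correlation and mixtures of product measures. Kybernetika
{\bf 56}, 459--499 (2020)

\bibitem{Bakshi}
Bakshi, A., Bostanci, J., Kretschmer, W., Landau, Z., Li, J., Liu, A., O'Donnell, R.,
Tang, E.: Learning the closest product state. Proc. STOC 2025

\bibitem{BCDD}
Barron, A.R., Cohen, A., Dahmen, W., DeVore, R.: Approximation and learning by greedy
algorithms. Ann. Statist. {\bf 36}, 64--94 (2008)

\bibitem{BM}
Beylkin, G., Mohlenkamp, M.J.: Algorithms for numerical analysis in high dimensions.
SIAM J. Sci. Comput. {\bf 26}, 2133--2159 (2005)

\bibitem{BMP}
Beylkin, G., Mohlenkamp, M.J., P\'erez, F.: Approximating a wavefunction as an
unconstrained sum of Slater determinants. J. Math. Phys. {\bf 49}, 032107 (2008)

\bibitem{BH}
Brand\~ao, F.G.S.L., Harrow, A.W.: Product-state approximations to quantum states.
Comm. Math. Phys. {\bf 342}, 47--80 (2016)

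\bibitem{BP}
Braunstein, S.L., Pati, A.K.: Quantum information cannot be completely hidden in
correlations. Phys. Rev. Lett. {\bf 98}, 080502 (2007)

\bibitem{DDGS}
Dahmen, W., DeVore, R., Grasedyck, L., S\"uli, E.: Tensor-sparsity of solutions to
high-dimensional elliptic partial differential equations. Found. Comput. Math.
{\bf 16}, 813--874 (2016)

\bibitem{dSL}
de Silva, V., Lim, L.-H.: Tensor rank and the ill-posedness of the best low-rank
approximation problem. SIAM J. Matrix Anal. Appl. {\bf 30}, 1084--1127 (2008)

\bibitem{EU}
Eisenmann, H., Uschmajew, A.: Maximum relative distance between real rank-two and
rank-one tensors. Ann. Mat. Pura Appl. {\bf 202}, 993--1009 (2023)

\bibitem{Grasedyck}
Grasedyck, L.: Hierarchical singular value decomposition of tensors. SIAM J. Matrix
Anal. Appl. {\bf 31}, 2029--2054 (2010)

\bibitem{Hackbusch}
Hackbusch, W.: Tensor Spaces and Numerical Tensor Calculus. Springer, Cham (2019)

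\bibitem{HL}
Hillar, C.J., Lim, L.-H.: Most tensor problems are NP-hard. J. ACM {\bf 60}, Art. 45
(2013)

\bibitem{KU}
Kressner, D., Uschmajew, A.: On low-rank approximability of solutions to
high-dimensional operator equations and eigenvalue problems. Linear Algebra Appl.
{\bf 493}, 556--572 (2016)

\bibitem{LLM}
Le Bris, C., Leli\`evre, T., Maday, Y.: Results and questions on a nonlinear
approximation approach for solving high-dimensional partial differential equations.
Constr. Approx. {\bf 30}, 621--651 (2009)

\bibitem{NC}
Nielsen, M.A., Chuang, I.L.: Quantum Computation and Quantum Information. Cambridge
University Press, Cambridge (2000)

\bibitem{Oseledets}
Oseledets, I.V.: Tensor-train decomposition. SIAM J. Sci. Comput. {\bf 33}, 2295--2317
(2011)

\bibitem{Petrova}
Petrova, G.: Rescaled pure greedy algorithm for Hilbert and Banach spaces. Appl.
Comput. Harmon. Anal. {\bf 41}, 852--866 (2016)

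\bibitem{Pisier}
Pisier, G.: Remarques sur un r\'esultat non publi\'e de B. Maurey. S\'eminaire
d'Analyse Fonctionnelle 1980--81, Exp. 5, \'Ecole Polytechnique

\bibitem{RS}
Reardon-Smith, O.: Exponential lower bounds on ranks in fermionic and bosonic linear
optics. arXiv:2610.03699 (2026)

\bibitem{SWZ}
Song, Z., Woodruff, D.P., Zhong, P.: Relative error tensor low rank approximation.
Proc. SODA 2019, 2772--2789

\bibitem{WWLL}
Wei, F., Wu, K.-W., Liu, Z., Liu, Z.-W.: Robust exponential lower bounds for fermionic
and bosonic Gaussian ranks. arXiv:2610.02172 (2026)

\bibitem{YB}
Yang, Y., Barron, A.: Information-theoretic determination of minimax rates of
convergence. Ann. Statist. {\bf 27}, 1564--1599 (1999)

\bibitem{Ys}
Yserentant, H.: An iterative method for the solution of Laplace-like equations in high
and very high space dimensions. Numer. Math. {\bf 156}, 777--811 (2024). We refer to
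the rewritten version, arXiv:2403.00682

\end{thebibliography}

\end{document}
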